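# Locality of the random-cluster free energy and the Bethe formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the random-cluster model converges along every Benjamini–Schramm convergent sequence of sparse graphs, for every cluster weight $q>0$ and at every temperature. In particular, the normalized logarithm of the Tutte polynomial converges on the whole quadrant $x,y\ge1$. When the limit is a random tree, the free energy is given by the Bethe formula. This covers the ferromagnetic Potts model on Erdős–Rényi graphs. For $q\ge1$, away from first-order transitions, the measures converge too. Their limit is a factor of i.i.d. which, in zero field, satisfies the wired specification. The main tool is a locality theorem for general attractive spin systems.

## 1. Introduction

For a finite simple graph $G=(V,E)$ and parameters $q>0$, $w>0$, $B\ge0$, let
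$$Z_G=\sum_{\omega\subseteq E}w^{|\omega|}\prod_{C}\big(e^{B|C|}+q-1\big),\qquad F_G=\frac{\log Z_G}{|V|},$$
where $C$ runs over the clusters of $(V,\omega)$ and $|C|$ counts vertices. Let $\phi_G$ be the corresponding probability measure. For $B=0$ it is the random-cluster measure with $p=w/(1+w)$. For integer $q$, $Z_G$ is the Potts partition function with inverse temperature $\log(1+w)$ and field $B$.

We write $G_n\to(G,o)$ if, for a uniform vertex $o_n$ of $G_n=(V_n,E_n)$, the ball of each radius about $o_n$ converges in law to that about $o$, and $\deg o_n$ is uniformly integrable. The limit is unimodular, that is, it satisfies the mass-transport principle [AL].

On $\mathbb Z^d$, boundary conditions do not affect the free energy. On a tree the boundary is a positive fraction of the volume. Häggström [H] and Grimmett and Janson [GJ] found many different random-cluster measures on a regular tree, both by varying the wiring at infinity and within the wired specification. This leaves a basic question. Does the local geometry of a large finite graph determine its thermodynamics, and if so, which infinite-volume state is selected?

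### Previous results

*Regular trees.* Häggström's conjecture on low-temperature uniqueness was proved by Blanca, Gheissari, Park and Zhang [BGPZ], and Park [P] treated $q<1$. For graphs converging to a regular tree, the free energy is known for $q\ge2$ [DMSS, HJP, BBC, CH], and local limits are studied in [BDS, DZ]. For $q<2$ only part of the parameter range was known; see [BC] and [BBC, Theorem 1.2].

*General trees.* The Bethe formula is known for $q=2$ [DM, DMS]. Dembo, Montanari and Sun [DMS] formulated it for all unimodular trees, and proved it for the Potts model in regimes where the free and ordered boundary conditions agree. Can and van der Hofstad [CH] obtained the Bethe lower bound for $q\ge2$ and treated high-field and low-temperature regimes.

*General limits.* Convergence was known for weak interactions [BCKL], for $q$ large in terms of $w$ and the maximum degree [CF], for $q=2$ by Lee–Yang theory (see [BBC]), and for spanning trees [Ly]. Montanari and Ren [MR] recently proved it for Ising models under a spectral high-temperature condition.

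To my knowledge, the limit at all temperatures was unknown even for the three-state Potts model on $G(n,c/n)$.

### Results

**Theorem 1 (locality).** *Let $G_n\to(G,o)$. For all $q>0$, $w>0$ and $B\ge0$, the limit $F=\lim F_{G_n}$ exists and depends only on the parameters and the law of $(G,o)$. The same holds for $|V_n|^{-1}\log T_{G_n}(x,y)$ for all $x,y\ge1$, where $T_G$ is the Tutte polynomial.*

The points $(2,1)$ and $(1,2)$ count forests and connected spanning subgraphs.

A *block factor* decides the state of each edge from a ball of fixed radius whose vertices and edges carry i.i.d. labels. We say that the measures $\phi_{G_n}$ are *locally sampled* if, for each $\eta>0$, some block factor $\omega'$ can be coupled with $\omega_n\sim\phi_{G_n}$ so that $\limsup_n|V_n|^{-1}\mathbb E|\omega_n\triangle\omega'|\le\eta$.

**Theorem 2 (the selected measure).** *Let $G_n\to(G,o)$, $q\ge1$ and $B\ge0$. Suppose that $F$ is differentiable in $w$ at the given value; by convexity in $\log w$, this excludes at most countably many values. Then the $\phi_{G_n}$ are locally sampled, and $(G_n,o_n,\omega_n)$ converges in law to $(G,o,\omega^*)$, where $\omega^*$ is a factor of i.i.d. determined by the parameters and the law of $(G,o)$.*

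*If $B=0$, then $\omega^*$ satisfies the wired specification. That is, given all other edges, $e$ is open with probability $w/(1+w)$ if its ends are joined in $\omega^*\setminus e$ or both lie in infinite clusters of $\omega^*\setminus e$, and with probability $w/(q+w)$ otherwise.*

On a regular tree this says that the limit belongs to the class $\mathcal R^1_{p,q}$ of [GJ]. The exceptional values cannot be included, since at a first-order transition the limit can depend on the sequence [DZ].

To state the Bethe formula, put
$$g(r)=\log\frac{(1+w)e^r+q-1}{e^r+w+q-1},\qquad x(r)=\frac{e^r-1}{e^r+q-1},\qquad \kappa(x,y)=\frac{1+(q-1)xy}{q},$$
$$Z_\star(x_1,\dots,x_d)=e^B\prod_{i=1}^d\Big(1+w\frac{1+(q-1)x_i}{q}\Big)+(q-1)\prod_{i=1}^d\Big(1+w\frac{1-x_i}{q}\Big).$$
A *solution* on a unimodular tree $T$ is a family of messages $r_{v\to u}\ge0$, given by a measurable function of $(T,v,u)$, such that
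$$r_{v\to u}=B+\sum_{c\sim v,\ c\ne u}g(r_{c\to v}).\tag{1}$$
With $x_{v\to u}=x(r_{v\to u})$, its Bethe free energy is
$$\Phi(r)=\mathbf E\Big[\log Z_\star\big((x_{u\to o})_{u\sim o}\big)-\frac12\sum_{u\sim o}\log\big(1+w\kappa(x_{u\to o},x_{o\to u})\big)\Big].$$
Iterating (1) from $+\infty$ gives the largest solution $r^{\max}$. Let $T_{v\to u}$ be the component of $v$ in $T$ minus the edge $uv$, rooted at $v$.

**Theorem 3 (Bethe formula).** *Let $G_n\to(T,o)$, where $T$ is almost surely a tree, and let $w>0$, $B\ge0$.*

*(a) If $0<q\le2$, then $F=\Phi(r^{\max})$.*

*(b) If $q>2$, then $F=\max_r\Phi(r)$, the maximum being over solutions. It is attained at a solution in which $r_{v\to u}$ depends only on $T_{v\to u}$.*

**Corollary 4.** *For the Erdős–Rényi graph $G(n,c/n)$, the free energy converges in probability to*
$$\mathbb E\log Z_\star\big(x(r_1),\dots,x(r_N)\big)-\frac c2\,\mathbb E\log\big(1+w\kappa(x(r_1),x(r_2))\big).$$
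*Here $N$ is Poisson$(c)$, and the $r_i\ge0$ are i.i.d., independent of $N$, with a law solving $r\overset d=B+\sum_{i\le N}g(r_i)$. For $q\le2$ one takes the largest such law. For $q>2$ one maximizes over such laws.*

### The main idea

The free energy is the value of a control problem. One visits the sites in random order and opens each with a chosen probability. The optimal choices depend on the whole graph, so in the local limit they carry extra randomness. We remove it by taking *conditional quantiles*. On average this preserves the entropy term and, for an attractive system, does not decrease the log-weight term. The result is a strategy that can be run on any graph with the same local statistics. No uniqueness of Gibbs measures is needed.

The control problem is a discrete analogue of the Boué–Dupuis formula [BD]. Random orders are used to compute entropy in [AP]. The rearrangement draws on the Lovász extension [Lo], Ruozzi's inequality for graph covers [R], and the transport proof of the four functions theorem [GRST]. For $q<1$ we deduce locality from rapid mixing, a strategy also used in [MR].

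## 2. Preliminaries

Let $\chi_k=(e^{Bk}-1)/(e^{Bk}+q-1)$. Join a ghost vertex to every vertex by an edge of weight $e^B-1$. The zero-field model on this larger graph has marginal $\phi_G$. Given $\omega$, each cluster $C$ is attached to the ghost independently with probability $\chi_{|C|}$.

The odds $\lambda_e(\omega)=\phi_G(\omega\cup e)/\phi_G(\omega\setminus e)$ are
$$\lambda_e(\omega)=\begin{cases}w&\text{if the ends of $e$ are joined in }\omega\setminus e,\\ w\kappa(\chi_j,\chi_k)&\text{if they lie in distinct clusters of $\omega\setminus e$, of sizes }j,k.\end{cases}\tag{2}$$
They lie between $w$ and $w/q$. For $q\ge1$ they are nondecreasing in $\omega$ and in $B$.

For $B>0$ we have $\chi_k\uparrow1$, and we extend (2) to infinite graphs by setting $\chi_\infty=1$. Let $\lambda_e^R$ be (2) computed inside the $R$-ball about $e$. A cluster that reaches the boundary of this ball has at least $R$ vertices. Hence
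$$\sup_{G,e,\omega}|\lambda_e^R(\omega)-\lambda_e(\omega)|\to0\quad\text{as }R\to\infty,\text{ for }B>0.\tag{3}$$

We use two stability bounds, with $c_q=\max(1,1/q)$.

- **(S1)** Changing $B$ by $\delta$ changes the log-weight of each configuration by at most $c_q\delta|V|$.
- **(S2)** Deleting an edge changes $\log Z_G$ by at most $\log(1+c_qw)$, since $Z_G/Z_{G-e}=1+\phi_{G-e}(\lambda_e)$.

Two sequences with the same limit can be interleaved. So convergence along every sequence implies that the limit depends only on the law of $(G,o)$.

## 3. Locality for attractive systems

In this section graphs may carry vertex marks from a countable set, and $G_n\to(G,o)$ as marked graphs. Let $f_n:2^{V_n}\to\mathbb R$ satisfy $f_n(\emptyset)=0$. Put $Z_n=\sum_Ae^{f_n(A)}$ and $\mu_n=e^{f_n}/Z_n$.

Call $(f_n)$ *regular* if $f_n(A\cup v)-f_n(A\setminus v)=D(G_n,v,A)$ for an isomorphism-invariant function $D$, defined also on $G$, with the following properties.

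1. $D$ is nondecreasing in $A$.
2. $D$ is a uniform limit of functions depending only on a ball of fixed radius about $v$.
3. $|D(G,v,A)|\le M(G,v)$, where $M$ depends on a ball of fixed radius and $M(G_n,o_n)$ is uniformly integrable.

Call $(f_n)$ *attractive* if for each $\varepsilon>0$ there is a regular $(f_n')$ with $|f_n-f_n'|\le\varepsilon|V_n|$.

Give each vertex two independent uniform labels $t_v,U_v\in[0,1]$. Write $\mathbf E_n$ and $\mathbf E$ for expectation over the labelled rooted graphs $(G_n,o_n)$ and $(G,o)$. A *factor* $y$ is a measurable function of the labelled rooted graph, and $y_v$ is its value when the root is moved to $v$. It is *local* if it depends on a ball of fixed radius. We identify $\{0,1\}$-valued factors with vertex sets.

There are countably many unlabelled balls, so the laws of labelled balls converge in total variation. Thus $\mathbf E_ny_o\to\mathbf Ey_o$ for every bounded local $y$. This extends to uniform limits of local factors that are dominated by $M$.

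For regular $(f_n)$ and a factor set $A$, define
$$\mathcal E(A)=\mathbf E\big[\mathbf 1_{o\in A}\,D(G,o,\{v\in A:t_v<t_o\})\big].$$
Adding the elements of $A$ in order of $t$ shows that
$$\mathcal E(A)=\lim_n|V_n|^{-1}\mathbf E_nf_n(A)\quad\text{for local }A.\tag{4}$$

The functional $\mathcal E$ is bounded, and it is continuous for the distance $\mathbf P(o\in A\triangle A')$. Indeed, a convergent sequence has a subsequence converging almost surely at the root. By unimodularity it then converges at every vertex, and dominated convergence applies. Local sets are dense. So property 1 and (4) give
$$\mathcal E(A\cup A')+\mathcal E(A\cap A')\ge\mathcal E(A)+\mathcal E(A').\tag{5}$$

For attractive $(f_n)$, (4) shows that the functionals of the regular approximations converge uniformly. We call the limit $\mathcal E$. It is bounded and continuous, and satisfies (4) and (5).

The *past* is $\Pi=(G,o,(t_v)_v,(U_v)_{v:\,t_v<t_o})$. A *rule* is a $[0,1]$-valued factor $a$ that is a function of the past. Let $h$ be the binary entropy function, and set
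$$A^a=\{v:U_v\le a_v\},\qquad \mathcal V(a)=\mathbf Eh(a_o)+\mathcal E(A^a).$$
Then $\mathcal V$ is continuous in $L^1$. Local rules are dense, by martingale convergence.

**Theorem 5.** *Let $(f_n)$ be attractive.*

*(i) $\lim_n|V_n|^{-1}\log Z_n=\max_a\mathcal V(a)$, the maximum being over rules.*

*(ii) Suppose that the limit in (i) for $f_n(A)+z|A|$ is differentiable at $z=0$. Then the optimal rule $a^*$ is unique. One can couple $\omega_n\sim\mu_n$ with the labels so that*
$$|V_n|^{-1}\mathbf E_n|\omega_n\triangle A^b|\to\mathbf E|a^*_o-b_o|\quad\text{for every local rule }b,\tag{6}$$
*and $(G_n,o_n,\omega_n)$ converges in law to $(G,o,A^{a^*})$.*

We first prove a form of Jensen's inequality.

**Lemma 6.** *Let $\omega_n\subseteq V_n$ be random sets, coupled with the labels and independent of the root. Let $X$ be a $[0,1]$-valued factor such that*
$$\mathbf E_n[y_o\mathbf 1_{o\in\omega_n}]\to\mathbf E[y_oX_o]\quad\text{for every bounded local }y.\tag{7}$$
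*Then $\limsup_n|V_n|^{-1}\mathbf E_nf_n(\omega_n)\le\int_0^1\mathcal E(\{X\ge s\})\,ds$.*

*Proof.* By approximation we may assume that $(f_n)$ is regular. Let $y$ be a local $[0,1]$-valued factor. Order the vertices lexicographically by $(y_v,t_v)$, and put $c_v=D(G_n,v,\{u:u>v\})$. Adding the elements of a set $A$ in decreasing order, property 1 gives
$$f_n(A)\le\sum_{v\in A}c_v,$$
with equality when $A=\{y\ge s\}$. In particular $\sum_vc_vy_v=\int_0^1f_n(\{y\ge s\})\,ds$.

The factor $c$ is a uniform limit of local factors and is dominated by $M$, so (7) extends to it. Using (4), we get
$$\limsup_n\frac{\mathbf E_nf_n(\omega_n)}{|V_n|}\le\mathbf E[c_oX_o]\le\int_0^1\mathcal E(\{y\ge s\})\,ds+\mathbf E\big[M\,|X_o-y_o|\big].$$
Now let $y\to X$ in $L^1$. Since
$$\int_0^1\mathbf P\big(o\in\{y\ge s\}\triangle\{X\ge s\}\big)\,ds=\mathbf E|X_o-y_o|,$$
the claim follows from the boundedness and continuity of $\mathcal E$. ∎

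*Proof of Theorem 5.*

**Lower bound.** Run a local rule $a$ on $G_n$. Given $t$ and the earlier $U$'s, the state of $v$ is Bernoulli$(a_v)$. These data also determine all earlier states. By the chain rule, the entropy of $A^a$ given $t$ is at least $\sum_v\mathbf E_nh(a_v)$. The Gibbs variational inequality gives
$$\log Z_n\ge\mathbf E_n\Big[\sum_vh(a_v)+f_n(A^a)\Big].$$
By (4) and density, $\liminf_n|V_n|^{-1}\log Z_n\ge\sup_a\mathcal V(a)$.

**Upper bound.** Sample $\omega_n\sim\mu_n$ in order of $t$. Let $p_v$ be the conditional $\mu_n$-probability that $v$ is present, given the earlier states, and include $v$ when $U_v\le p_v$. The chain rule is now exact:
$$|V_n|^{-1}\log Z_n=\mathbf E_nh(p_o)+|V_n|^{-1}\mathbf E_nf_n(\omega_n).\tag{8}$$

From any subsequence, extract a further one along which $(\Pi,p_o)$ converges in law. Let $\nu_\Pi$ be the conditional law of the second coordinate given the first, in the limit. Then
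$$\mathbf E_nK(\Pi,p_o)\to\mathbf E\int K(\Pi,p)\,\nu_\Pi(dp)\tag{9}$$
whenever $K$ is bounded, measurable, local in $\Pi$ and equicontinuous in $p$. To see this, interpolate in $p$ to reduce to products $K_1(\Pi)K_2(p)$. Then approximate $K_1$ in $L^1$ by continuous functions of the same ball, using convergence in total variation.

Given $(\Pi,p_o)$ on $G_n$, the labels $U_v$ with $t_v\ge t_o$ are still i.i.d. uniform. For a bounded local factor $y$, let $K(\Pi,p)$ be the integral of $y_o\mathbf 1\{U_o\le p\}$ over these labels. It is local, and uniformly Lipschitz in $p$. So (9) gives (7) with
$$X_o=\nu_\Pi([U_o,1]).$$

For $s\in(0,1)$ define the quantile
$$a^s=\max\{p:\nu_\Pi([p,1])\ge s\}.$$
This is a rule, and $A^{a^s}=\{X\ge s\}$. If $s$ is uniform, then $a^s$ has law $\nu_\Pi$ given $\Pi$. Hence $\mathbf E_nh(p_o)\to\int_0^1\mathbf Eh(a^s_o)\,ds$ by (9). By (8) and Lemma 6, along the subsequence,
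$$\limsup_n|V_n|^{-1}\log Z_n\le\int_0^1\mathcal V(a^s)\,ds\le\sup_a\mathcal V(a).$$
This proves (i), and shows that $a^s$ is optimal for almost every $s$.

**Part (ii).** The limit with field $z$ is $\max_a[\mathcal V(a)+z\mathbf Ea_o]$. Differentiability therefore forces all optimal rules to have the same mean. Suppose that $a$ and $a'$ are optimal. By (5), so are $a\vee a'$ and $a\wedge a'$. These have equal means, so $a=a'$.

It follows that $a^s=a^*$ for almost every $s$, so $X_o=\mathbf 1\{U_o\le a^*_o\}$. This does not depend on the subsequence, so (7) holds along the full sequence. Taking $y=1-2\cdot\mathbf 1_{A^b}$ in (7) gives (6).

Finally, a set of density $\eta$ meets the $R$-ball about $o_n$ with probability at most $L\eta$ plus the probability that the $2R$-ball has more than $L$ vertices. So (6), with $b\to a^*$, gives convergence in law. ∎

**Corollary 7.** *The free energy converges along $G_n\to(G,o)$ for:*

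- *the ferromagnetic Ising model with bounded fields of arbitrary signs, given as marks;*
- *the hard-core model at any fugacity $\lambda>0$, if the $G_n$ are bipartite.*

*Proof.* The first model is regular. For the second, take two copies of $G_n$ with opposite proper 2-colourings. These converge as marked graphs. The weight $\lambda^{|A|}e^{-Ke(A)}$, where $e(A)$ counts the edges inside $A$, becomes regular after complementing one colour class and normalizing.

Split $A$ into its isolated vertices and the rest, $W$. Since $e(A)\ge|W|/2$, this partition function lies between the hard-core one and $(1+\lambda e^{-K/2})^{|V|}$ times it. Let $K\to\infty$. ∎

## 4. The random-cluster model with $q\ge1$

Subdivide each edge of $G_n$ by a marked vertex. The subdivided graphs converge, by uniform integrability of the degrees. Let
$$f_n(A)=\log\frac{\phi_{G_n}(A\cap E_n)}{\phi_{G_n}(\emptyset)},$$
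so that the original vertices carry independent dummy spins. For $B>0$ this system is regular, by (2) and (3). For $B=0$ it is attractive, by (S1). The field $z$ multiplies $w$ by $e^z$, and adds a smooth term for the dummy spins.

Theorem 5 therefore gives the convergence of $F_{G_n}$ for $q\ge1$, and all of Theorem 2 except the wired specification.

To prove the specification, write $\phi^B$ for the measure on $G_n$ in field $B$, and let $\pi_e^B=\lambda_e/(1+\lambda_e)$ in that field. By Holley's inequality, $\phi^B$ dominates $\phi^0$. Also $\pi^B_e$ is increasing in $\omega$, and $\pi^B_e\ge\pi^0_e$. Therefore
$$\sum_e\phi^0|\pi_e^B-\pi_e^0|\le\sum_e\big[\phi^B(\pi^B_e)-\phi^0(\pi^0_e)\big]=\phi^B(|\omega|)-\phi^0(|\omega|).$$
The mean $\phi^B(|\omega|)$ is the derivative of the convex function $\log w\mapsto\log Z_{G_n}$. By (S1) and the differentiability of $F$ in $w$ at $B=0$,
$$\lim_{B\downarrow0}\limsup_n|V_n|^{-1}\sum_e\phi^0|\pi_e^B-\pi_e^0|=0.\tag{10}$$

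Let $Y_e$ be a bounded local function of $(G,e,\omega\setminus e)$. On $G_n$ we have $\sum_e\phi^0[Y_e(\mathbf 1_{e\in\omega}-\pi^0_e)]=0$. By (10), we may replace $\pi^0_e$ by $\pi^B_e$ at a cost per vertex that vanishes as $B\downarrow0$. By (3), we may then let $n\to\infty$. Finally let $B\downarrow0$. On the limit graph $\chi_\infty=1$, while $\chi_k\to0$ for finite $k$. So $\pi^B_e$ converges pointwise to the wired conditional probability. As $Y_e$ was arbitrary, Theorem 2 follows. ∎

## 5. The random-cluster model with $q<1$

We use two published results.

- **Brändén and Huh [BH].** For a matroid on $m$ elements and $0<q\le1$, the polynomial $\sum_Aq^{-\operatorname{rk}A}z^Az_0^{m-|A|}$ is Lorentzian. The Lorentzian polynomials are the homogeneous strongly log-concave polynomials. They are closed under products, nonnegative linear substitutions and polarization.
- **Cryan, Guo and Mousa [CGM].** Let a measure on $N$-element sets have a strongly log-concave generating polynomial. Consider the walk that deletes a uniform element, and then adds an element with probability proportional to the measure of the resulting set. Its Dirichlet form $\mathcal Q$ satisfies $\operatorname{Ent}\rho\le N\mathcal Q(\rho,\log\rho)$ for all $\rho>0$.

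Inequalities of the following kind appear in [CCCYZ]. We derive the form we need.

**Lemma 8.** *For $q\le1$, $B\ge0$ and every positive function $\rho$,*
$$\operatorname{Ent}_{\phi_G}\rho\le\mathcal D(\rho):=\sum_\omega\sum_{e\notin\omega}\phi_G(\omega)\lambda_e(\omega)\big(\rho(\omega\cup e)-\rho(\omega)\big)\log\frac{\rho(\omega\cup e)}{\rho(\omega)}.$$

*Proof.* Apply [BH] to the graph with the ghost. Substitute $wz_e$ for the variables of ordinary edges and $(e^B-1)z_0$ for those of ghost edges, and multiply by a power of $z_0$. This shows that $\sum_\omega\phi_G(\omega)z^\omega z_0^{N-|\omega|}$ is Lorentzian for all large $N$.

Polarize $z_0$ into $N$ variables. Then [CGM] applies to the measure giving mass $\phi_G(\omega)/\binom N{|\omega|}$ to each set $\omega\sqcup Y$ with $Y\subseteq[N]$ and $|Y|=N-|\omega|$.

Fix $G$ and let $N\to\infty$. The walk moves $\omega$ to $\omega\setminus e$ with probability $(1+o(1))/N$. It moves $\omega$ to $\omega\cup e$ with probability $(\lambda_e+o(1))/N$. Other changes of $\omega$ have probability $O(N^{-2})$. Hence $N\mathcal Q(\rho,\log\rho)\to\mathcal D(\rho)$. ∎

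**Proposition 9.** *Fix $q\le1$, $w>0$, $B>0$, $\Delta$ and $\eta>0$. There is a block factor that, on every graph of maximum degree at most $\Delta$, can be coupled with $\phi_G$ at expected Hamming distance at most $\eta|E|$.*

*Proof.* Write $\phi=\phi_G$ and $\Lambda=w/q$. Given $\varepsilon\le1/4$, use (3) to choose $R$ with $|\lambda_e^R-\lambda_e|\le\varepsilon\lambda_e$. Starting from $\emptyset$, run the chain that closes each open edge at rate $1$ and opens each closed edge at rate $\lambda_e^R$. Let $\rho_t$ be its density with respect to $\phi$, and let $H(t)=\operatorname{Ent}_\phi\rho_t$. Then
$$H'(t)=-\mathcal D(\rho_t)+\sum_\omega\sum_{e\notin\omega}\phi(\omega)\rho_t(\omega)(\lambda^R_e-\lambda_e)\log\frac{\rho_t(\omega\cup e)}{\rho_t(\omega)}.$$

For $a,b>0$ we have $a|\log(b/a)|\le a+2(b-a)\log(b/a)$, because $|\log(b/a)|>1$ implies $|b-a|>a/2$. With Lemma 8 this gives $H'\le-H/2+\varepsilon\Lambda|E|$. Also $H(0)=-\log\phi(\emptyset)\le\Lambda|E|$. Hence
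$$H(t)\le\Lambda|E|(e^{-t/2}+2\varepsilon).$$

Let $Y$ be 1-Lipschitz for Hamming distance, and let $0<s\le1$. Lemma 8 gives $\operatorname{Ent}_\phi e^{sY}\le2\Lambda|E|s^2\phi(e^{sY})$. Integrating in $s$ (Herbst's argument) gives $\log\phi(e^{s(Y-\phi(Y))})\le2\Lambda|E|s^2$. By the entropy inequality,
$$\phi(\rho_tY)-\phi(Y)\le H(t)/s+2\Lambda|E|s.$$
Choose $s$, then $t$ and $\varepsilon$, to make this at most $\eta|E|/2$. By Kantorovich duality, the chain at time $t$ couples with $\phi$ at that expected distance.

The chain has bounded rates and finite range, and the degrees are bounded. In its graphical construction, the state of an edge at time $t$ is therefore determined by the clocks in a ball of fixed radius, except with probability $\eta/2$. This gives the block factor. ∎

*Proof of Theorem 1.* The case $q\ge1$ was proved in Section 4. Let $q<1$, and first assume $B>0$ and bounded degrees. By Proposition 9,
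$$\partial_wF_{G_n}=\frac{\phi_{G_n}(|\omega|)}{w|V_n|}$$
converges for each $w$. It is at most $|E_n|/(q|V_n|)$, and $F_{G_n}=\log(e^B+q-1)$ at $w=0$. So $F_{G_n}$ converges, by dominated convergence.

For unbounded degrees, delete all edges meeting a vertex of degree greater than $\Delta$. The truncated graphs converge. By (S2) and uniform integrability, the error tends to zero uniformly as $\Delta\to\infty$. The case $B=0$ follows from (S1).

For $x,y>1$ we have $T_G(x,y)=(x-1)^{-k(G)}(y-1)^{-|V|}Z_G$, with $q=(x-1)(y-1)$, $w=y-1$ and $B=0$. Here $k(G)$ counts components. The ratio $k(G_n)/|V_n|$ converges, being the mean reciprocal size of the root's component.

Finally, $T_G$ has nonnegative coefficients, and degrees at most $|V|$ in $x$ and $|E|$ in $y$. So the functions $|V_n|^{-1}\log T_{G_n}$ are equicontinuous on $[1,\infty)^2$, and convergence extends to the boundary. ∎

## 6. The Bethe formula for $q\le2$

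**Step 1: uniqueness for $B>0$.** This is the concavity argument familiar from the Ising model [DM]. We have $g(0)=0$, $g(\infty)=\log(1+w)$ and
$$g'(r)=\frac{w(w+q)e^r}{((1+w)e^r+q-1)(e^r+w+q-1)}.$$
Up to a positive factor and an additive constant, $1/g'$ equals $(1+w)e^r+(q-1)(w+q-1)e^{-r}$. For $0<q\le2$ we have $(q-1)(w+q-1)\le1+w$. So $g$ is strictly concave on $[0,\infty)$.

Let $B>0$, and let $r,r'\ge0$ satisfy (1) on a locally finite tree. The supremum $\tau$ of $g(r)/g(r')$ over directed edges is finite, since $r'\ge B$. If $\tau>1$, then (1) gives $r\le\tau r'$. Hence
$$\tau\le\sup_{z\ge B}\frac{g(\tau z)}{g(z)}<\tau,$$
a contradiction. The strict inequality holds by strict concavity, and because the ratio tends to $1$ at infinity. By symmetry, $r=r'$.

Thus the iterations of (1) from $0$ and from $\infty$ have the same limit. Each message is therefore continuous in $w$ and in the tree, for the local topology. It is also nondecreasing in $w$, since $g(r)$ is for $r\ge0$. As $B\downarrow0$, the messages decrease to the largest solution at $B=0$.

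The integrand of $\Phi$ is $O(1+\deg o)$. By (S1), (S2) and dominated convergence, it suffices to treat $B>0$ and degrees at most $\Delta$. For the same reasons, we may delete each edge independently with probability $1/N$, and let $N\to\infty$ afterwards.

To keep the sequence deterministic, let $H_n$ be the disjoint union of the graphs $(V_n,\{e:\xi_e\ne1\})$ over all $\xi\in[N]^{E_n}$. We prove the formula for $H_n$. By Theorem 2 and Proposition 9, the measures $\phi_{H_n}$ are locally sampled for all but countably many $w$. Fix such a $w$.

**Step 2: the edge density.** Choose uniformly one of the graphs $H$ in this union, and a vertex $v$ of it. Let $u_1,\dots,u_d$ be the neighbours of $v$. Let $H^-$ be $H$ with the edges at $v$ deleted.

The law of $(H^-,u_i)$ is at most $\Delta N^\Delta$ times the law of $(H,v)$. So for any fixed $R$, a sample of $\phi_{H^-}$ agrees with a block factor on the $R$-balls about all the $u_i$, with probability arbitrarily close to one. The distances between the $u_i$ in $H^-$ tend to infinity in probability, because the limit is a tree. The block factor is therefore asymptotically independent on these balls. Since $\chi_R\to1$, the variables $\chi_{|C(u_i)|}$ are asymptotically independent under $\phi_{H^-}$. Moreover, a cluster containing two of the $u_i$ is large, so it is attached to the ghost with probability $1-o(1)$.

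Thus, up to a total variation error tending to zero in mean, the connections among $u_1,\dots,u_d$ and the ghost have the following law. Each $u_i$ is joined to the ghost independently, with some probability $y_i$, and there are no other connections.

Restoring edges at $v$ reweights this law by bounded positive factors. For the independent law, let $\mathsf A$ and $(q-1)\mathsf C$ denote the two terms of $Z_\star(y_1,\dots,y_d)$. The configurations in which $v$ is not joined to the ghost have total weight $q\mathsf C$. The others have total weight $\mathsf A-\mathsf C$. So $v$ is joined to the ghost with probability $x(\log(\mathsf A/\mathsf C))$. Applied to all edges but one, this is the recursion (1).

Define $x_{u\to v}$ as the probability that $u$ is joined to the ghost in $H-uv$. We conclude, with errors tending to zero in mean, that:

- $x_{u_i\to v}=y_i$;
- these messages satisfy (1), written in the coordinates $x\in[0,1]$;
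- by (2), the edge $uv$ is open with probability $w\kappa/(1+w\kappa)$, where $\kappa=\kappa(x_{u\to v},x_{v\to u})$.

Every local limit point of the messages solves (1), so by Step 1 it is the unique solution. Therefore
$$\lim_n\partial_wF_{H_n}=\frac12\,\mathbf E\sum_{u\sim o}\frac{\kappa(x_{u\to o},x_{o\to u})}{1+w\kappa(x_{u\to o},x_{o\to u})}.\tag{11}$$

**Step 3: integration.** For each neighbour $u$ of $o$, expanding the product gives
$$Z_\star\big((x_{c\to o})_{c\sim o}\big)=Z_\star\big((x_{c\to o})_{c\ne u}\big)\,\big(1+w\kappa(x_{u\to o},x_{o\to u})\big).$$
This is an identity in $x_{u\to o}$ and in the weight of the edge $uo$. So $\log Z_\star$ and $\log(1+w\kappa)$ have the same partial derivatives in these two variables.

The messages are continuous and monotone in $w$, so the Stieltjes chain rule applies to the integrand of $\Phi$. The terms in $dx_{u\to o}$ and $dx_{o\to u}$ cancel in expectation, by mass transport. What remains is the right side of (11) times $dw$. Both $F$ and $\Phi$ equal $\log(e^B+q-1)$ at $w=0$. Integrating (11) proves Theorem 3(a). ∎

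## 7. The Bethe formula for $q>2$

**Step 1: reduction to two spins.** We use the reduction of [BBC, CH]. Give the spins $+$ and $-$ weights $e^B$ and $q-1$. Give edges the weights
$$\psi_{++}=1+w,\qquad\psi_{--}=1+\frac w{q-1},\qquad\psi_{+-}=\psi_{-+}=1.$$
Expanding over edges, the partition function is
$$Z'_G=\sum_\omega w^{|\omega|}\prod_C\big(e^{B|C|}+(q-1)^{|C|-e(C)}\big),\tag{12}$$
where $e(C)$ counts the open edges of $C$.

A tree cluster has the same factor as in $Z_G$. For any other cluster the factor is smaller, by a ratio of at most $q$. Since the limit is a tree, $G_n$ has only $o(|V_n|)$ vertex-disjoint cycles. Hence $|V_n|^{-1}\log Z'_{G_n}\to F$ along every sequence converging to $T$.

**Step 2: the Bethe functional.** For $b,b'\in[0,1]$ let
$$\Psi(b,b')=\max\{\mathbb E\log\psi_{\sigma\sigma'}-I(\sigma;\sigma')\}.$$
Here $I$ is mutual information, and the maximum is over couplings with $\mathbb P(\sigma=+)=b$ and $\mathbb P(\sigma'=+)=b'$. The function $\Psi$ is continuous.

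Put $\beta=\log(1+w)$ and $\ell(b)=\log\frac{(q-1)b}{1-b}$. On $\mathbb R$ we have $|g|\le\beta$, $g'>0$ and $\sup g'<1$. So for $b,b'\in(0,1)$ the equations
$$\ell(b)=r+g(r'),\qquad\ell(b')=r'+g(r)\tag{13}$$
have a unique real solution, which is Lipschitz in $(\ell(b),\ell(b'))$.

By Lagrange multipliers, the optimal coupling is proportional to $m_r(\sigma)\psi_{\sigma\sigma'}m_{r'}(\sigma')$, where $m_r$ is the probability vector proportional to $(e^r,q-1)$. Also $\partial_b\Psi=g(r')$, and $r'$ increases with $b'$. Hence $\Psi$ is supermodular (compare [WJ]) and $\beta$-Lipschitz in each variable. Note that $\Psi(b,1)=\beta b$.

For later use we allow fields $B_v$, given as marks, with $\mathbf E[\deg o+|B_o|]<\infty$. A *profile* is a marking $b\in[0,1]^{V(T)}$, possibly using extra randomness, such that $(T,o,b)$ is unimodular. Define
$$\mathcal B(b)=\mathbf E\Big[h(b_o)+B_ob_o+(1-b_o)\log(q-1)+\frac12\sum_{u\sim o}\Psi(b_o,b_u)\Big].$$
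For a finite graph $G$ and $b\in[0,1]^V$, define $\mathcal B_G(b)$ in the same way, with a uniform root. Both functionals satisfy
$$\mathcal B(b\vee b')+\mathcal B(b\wedge b')\ge\mathcal B(b)+\mathcal B(b').\tag{14}$$

Any real messages satisfying (1) define $b$ through $\ell(b_v)=B+\sum_{u\sim v}g(r_{u\to v})$, and then (13) holds on each edge. Let $L_{u\to v}$ be the mean of $\log(\psi m_{r_{u\to v}})(\sigma)$ when $\mathbb P(\sigma=+)=b_v$. The vertex term of $\mathcal B$ equals $\log Z_\star-\sum_uL_{u\to o}$. The edge term is
$$\Psi(b_o,b_u)=L_{u\to o}+L_{o\to u}-\log\big(1+w\kappa(x_{u\to o},x_{o\to u})\big).$$
If the messages are jointly unimodular with $T$, mass transport gives
$$\mathcal B(b)=\Phi(r).\tag{15}$$

**Lemma 10.** *There is a maximizing profile $b^*$ that is a function of the marked rooted tree and dominates every maximizing profile. It satisfies $|\ell(b^*_v)-B_v|\le\beta\deg v$. The real messages $r^*$ that it defines through (13) satisfy (1), with $B_v$ in place of $B$.*

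*Proof.* The laws of profiles form a weakly compact set on which $\mathcal B$ is continuous. So a maximizer $b$ exists.

Let $b^s$ be the $s$-quantile of the law of $b_o$ given $(T,o)$. It is a function of the rooted tree. Given the tree and a root edge $ou$, the conditional laws of $b_o$ and $b_u$ have quantiles $b_o^s$ and $b_u^s$, by mass transport. Among couplings with given marginals, the monotone coupling maximizes the mean of a supermodular function. Hence $\int_0^1\mathcal B(b^s)\,ds\ge\mathcal B(b)$, and almost every $b^s$ is a maximizer.

By (14), the maximizers that are functions of the tree are closed under $\vee$. They are also closed under increasing limits, so there is a greatest one, $b^*$. For any maximizing profile $b$ we have $b^s\le b^*$ for almost every $s$, and so $b\le b^*$.

The vertex term has derivative $B_v-\ell(b_v)$. The edge terms change at rate at most $\beta\deg v$. So if the stated bound failed, projecting onto its range would increase $\mathcal B$.

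Finally, perturb $b^*$ by a small multiple of a bounded function of $(T,v)$, supported where $\deg v+|B_v|$ is bounded. Differentiating and using mass transport gives $\ell(b_v^*)=B_v+\sum_{u\sim v}g(r^*_{u\to v})$. With (13), this is (1). ∎

**Step 3: $F=\mathcal B(b^*)$.** A random $k$-lift $G^{(k)}$ of a finite graph replaces each vertex by $k$ copies, and each edge by an independent uniform matching. There are $\exp(k\sum_vh(b_v)+o(k))$ spin configurations with plus-densities $b_v$ in the fibres. By Stirling's formula, each matching contributes mean weight $\exp(k\Psi(b_u,b_v)+o(k))$. This gives Vontobel's formula [V]:
$$\lim_{k\to\infty}\frac{\log\mathbb EZ'_{G^{(k)}}}{k|V|}=\max_b\mathcal B_G(b).$$

So $G_n$ has a lift whose two-spin free energy is at most $\max\mathcal B_{G_n}+1/n$, and another where it is at least $\max\mathcal B_{G_n}-1/n$. Any sequence of lifts of the $G_n$ converges to $T$. By Theorem 1 and Step 1, $F=\lim_n\max\mathcal B_{G_n}$.

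A local limit point of finite maximizers is a profile, so $F\le\mathcal B(b^*)$. Approximating $b^*$ by local functions and evaluating them on $G_n$ gives the reverse inequality. By (15), $F=\Phi(r^*)$. Moreover, $F\ge\Phi(r)$ for every jointly unimodular real family $r$ satisfying (1).

It remains to show that $r^*\ge0$, and that $r^*_{u\to v}$ depends only on $T_{u\to v}$.

**Step 4: nonnegativity.** The maxima of $\mathcal B$ and of each $\mathcal B_{G_n}$ are convex in $B$. First let $B>0$ lie outside the countable set where one of them is not differentiable. In each of these problems all maximizers have the same mean, so by (14) and Lemma 10 the maximizer is unique.

In the expansion (12), each cluster has spin $+$ with conditional probability at least $1/q$. Apply this to a graph with the edge $uv$ removed. It shows that, in the two-spin model on any finite graph,
$$\mathbb E\big[\psi_{\sigma_u\sigma_v}^{-1}\big(\mathbf 1\{\sigma_u=+\}-1/q\big)\big]\ge0.$$

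Now choose a $k$-lift of $G_n$ with probability proportional to $Z'$, and sample spins on it. By the count in Step 3, the empirical law of the spin pairs above $uv$ converges, as $k\to\infty$, to the optimal coupling of the unique maximizer. Averaged over the lifted edges, the inequality becomes $m_{r_{u\to v}}(+)\ge1/q$. This says that $r_{u\to v}\ge0$.

The finite maximizers converge locally to the unique maximizing profile $b^*$. Hence $r^*\ge0$.

For general $B\ge0$, (14) shows that $b^*$ is nondecreasing in the field. Its limit as $B'\downarrow B$ is a maximizer at $B$ and is at least $b^*(B)$, so it equals $b^*(B)$. Therefore $r^*\ge0$ for all $B\ge0$.

**Step 5: dependence on the subtree.** A message into a vertex pinned to $+$ depends only on the subtree it comes from. We show that pinning the receiving vertex hardly changes the message.

Take i.i.d. uniform labels $\xi_v$, and let
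$$S=S(K,\delta)=\{v:\deg v>K\text{ or }\xi_v\le\delta\}.$$
Given $o\notin S$, the component of $o$ in $T-S$ is unimodular. Give it the fields $B_v=B+\beta\,\#\{u\in S:u\sim v\}$. Define $b^S$ by Lemma 10 on these components, and set $b^S=1$ on $S$.

Since $\Psi(b,1)=\beta b$, the profile $b^S$ is the greatest maximizer of $\mathcal B$ among functions of $(T,\xi,v)$ that equal $1$ on $S$. By (14), it increases with $S$ and is at least $b^*$. Also $\mathcal B(b^S)\ge\mathcal B(b^*\vee\mathbf 1_S)$. So its decreasing limit as $K\uparrow\infty$ and $\delta\downarrow0$ is a maximizer, and therefore
$$b^S\downarrow b^*.\tag{16}$$

Extend the messages of the components as follows. Put $r^S_{u\to v}=\infty$ if $u\in S$, and $r^S_{u\to v}=\ell(b^S_u)-\beta$ if $u\notin S$ and $v\in S$. Then (1) holds for messages out of every vertex not in $S$. Write $y^S=g(r^S)$, which is bounded.

Fix $K$. Fix $\delta$ at which the monotone function $\delta\mapsto\mathbf Eb^S_o$ is differentiable; almost every $\delta$ qualifies. Let $S'=S(K,\delta+\varepsilon)$ and $d_v=b^{S'}_v-b^S_v\ge0$. Below, $C$ denotes constants independent of $L$ and of small $\varepsilon$. We have $\mathbf Ed_o\le C\varepsilon$. At unpinned vertices $|\ell|\le B+\beta K$. So (13) gives
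$$|y^{S'}_{u\to v}-y^S_{u\to v}|\le C(d_u+d_v)\quad\text{if }u,v\notin S'\setminus S.\tag{17}$$

Let $\Gamma_j$ be the sphere of radius $j$ about $o$ in $T-S$. Let $Q$ be the event that $o\in S'\setminus S$ and no other vertex of $S'\setminus S$ lies within distance $2L$ of $o$ in $T-S$. The $L$-balls about such vertices are disjoint. By mass transport,
$$\mathbf E\Big[\mathbf 1_Q\sum_{j\le L}\sum_{v\in\Gamma_j}d_v\Big]\le\mathbf Ed_o\le C\varepsilon.$$

On $Q$, apply (17) to the edges from $\Gamma_j$ to $\Gamma_{j-1}$, and propagate inward by (1). Since $g$ is 1-Lipschitz and messages out of $S$ do not change,
$$\sum_{u\sim o}|y^{S'}_{u\to o}-y^S_{u\to o}|\le C\sum_{v\in\Gamma_{j-1}\cup\Gamma_j}d_v\qquad(2\le j\le L).$$
Average this over $j$. The event $o\in S'\setminus S$ has probability of order $\varepsilon$, and given this event $Q$ has probability tending to $1$. Hence
$$\limsup_{\varepsilon\downarrow0}\mathbf E\Big[\sum_{u\sim o}|y^{S'}_{u\to o}-y^S_{u\to o}|\ \Big|\ o\in S'\setminus S\Big]\le\frac CL.$$

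When $o\in S'$, the message $y^{S'}_{u\to o}$ is a function of the labelled subtree $T_{u\to o}$. The message $y^S_{u\to o}$ does not depend on the value of $\xi_o$ in $(\delta,1]$. So, on the event $o\notin S$, it is an $L^1$ limit of functions of the labelled subtree, and is thus itself such a function.

Now let $K\uparrow\infty$ and $\delta\downarrow0$ through qualifying values. By (16) and (13), $g(r^*_{u\to o})$ is a function of the labelled subtree. It does not depend on the labels, so they can be integrated out. This proves Theorem 3(b). ∎

*Proof of Corollary 4.* The graphs $G(n,c/n)$ converge in probability to the Poisson Galton–Watson tree, and their mean degree converges to $c$. So Theorem 3 applies along almost surely convergent subsequences.

For $r^{\max}$ and $r^*$, each message depends only on its subtree. The messages into the root are therefore i.i.d., as are the two messages across an edge. Their law solves the distributional equation, and $\Phi$ takes the stated form. By monotone iteration, $r^{\max}$ has the largest such law.

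Conversely, let $q>2$ and take any law solving the equation. Place i.i.d. inward messages with this law at depth $k$, and compute the others by (1). These constructions are consistent in $k$, so they define messages on the whole tree. The two sides of a root edge are i.i.d., so the marked tree is unimodular. By Step 3, its value of $\Phi$ is at most $F$. ∎

The same proof applies to every unimodular Galton–Watson limit with finite mean degree. One uses the degree law in $Z_\star$, and the size-biased offspring law in the distributional equation.

## References

- [AL] D. Aldous, R. Lyons, Processes on unimodular random networks, *Electron. J. Probab.* 12 (2007).
- [AP] T. Austin, M. Podder, Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees, *J. Stat. Phys.* 170 (2018).
- [BBC] F. Bencs, M. Borbényi, P. Csikvári, Random cluster model on regular graphs, *Comm. Math. Phys.* 399 (2023).
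- [BC] F. Bencs, P. Csikvári, Evaluations of Tutte polynomials of regular graphs, *J. Combin. Theory Ser. B* 157 (2022).
- [BCKL] C. Borgs, J. Chayes, J. Kahn, L. Lovász, Left and right convergence of graphs with bounded degree, *Random Structures Algorithms* 42 (2013).
- [BD] M. Boué, P. Dupuis, A variational representation for certain functionals of Brownian motion, *Ann. Probab.* 26 (1998).
- [BDS] A. Basak, A. Dembo, A. Sly, Potts and random cluster measures on locally regular-tree-like graphs, arXiv:2312.16008.
- [BGPZ] A. Blanca, R. Gheissari, H. Park, X. Zhang, Uniqueness and mixing in the low-temperature random-cluster model on trees and random graphs, arXiv:2604.20693.
- [BH] P. Brändén, J. Huh, Lorentzian polynomials, *Ann. of Math.* 192 (2020).
- [CCCYZ] X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang, Rapid mixing on random regular graphs beyond uniqueness, arXiv:2504.03406.
- [CF] P. Csikvári, P. Frenkel, Benjamini–Schramm continuity of root moments of graph polynomials, *European J. Combin.* 52 (2016).
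- [CGM] M. Cryan, H. Guo, G. Mousa, Modified log-Sobolev inequalities for strongly log-concave distributions, *Ann. Probab.* 49 (2021).
- [CH] V. H. Can, R. van der Hofstad, Random cluster models on random graphs, arXiv:2503.17636.
- [DM] A. Dembo, A. Montanari, Ising models on locally tree-like graphs, *Ann. Appl. Probab.* 20 (2010).
- [DMS] A. Dembo, A. Montanari, N. Sun, Factor models on locally tree-like graphs, *Ann. Probab.* 41 (2013).
- [DMSS] A. Dembo, A. Montanari, A. Sly, N. Sun, The replica symmetric solution for Potts models on $d$-regular graphs, *Comm. Math. Phys.* 327 (2014).
- [DZ] H. Du, Y. Zhou, Characterizing the limiting critical Potts measures on locally regular-tree-like expander graphs, arXiv:2505.24283.
- [GJ] G. Grimmett, S. Janson, Branching processes, and random-cluster measures on trees, *J. Eur. Math. Soc.* 7 (2005).
- [GRST] N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, Transport proofs of some discrete variants of the Prékopa–Leindler inequality, *Ann. Sc. Norm. Super. Pisa* 22 (2021).
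- [H] O. Häggström, The random-cluster model on a homogeneous tree, *Probab. Theory Related Fields* 104 (1996).
- [HJP] T. Helmuth, M. Jenssen, W. Perkins, Finite-size scaling, phase coexistence, and algorithms for the random cluster model on random graphs, *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).
- [Lo] L. Lovász, Submodular functions and convexity, in *Mathematical Programming: The State of the Art*, Springer, 1983.
- [Ly] R. Lyons, Asymptotic enumeration of spanning trees, *Combin. Probab. Comput.* 14 (2005).
- [MR] A. Montanari, M. Ren, Free energy of Ising models under a spectral condition, arXiv:2608.06500.
- [P] H. Park, The $q<1$ random-cluster model on wired trees: uniqueness and negative dependence, arXiv:2608.08565.
- [R] N. Ruozzi, The Bethe partition function of log-supermodular graphical models, *NIPS* 2012.
- [V] P. Vontobel, Counting in graph covers: a combinatorial characterization of the Bethe entropy function, *IEEE Trans. Inform. Theory* 59 (2013).
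- [WJ] A. Weller, T. Jebara, Bethe bounds and approximating the global optimum, *AISTATS* 2013.
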